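# The Cheng–Yau conjecture in dimension two and for domains of finite type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a smoothly bounded pseudoconvex domain in $\mathbb C^2$ whose Bergman metric is Einstein is biholomorphic to the ball, with no assumption on the type of the boundary. We prove the same in every dimension for smoothly bounded pseudoconvex domains of finite D'Angelo type.

## 1. Introduction

Throughout, $\Omega\subset\mathbb C^n$, $n\ge2$, is a bounded pseudoconvex domain with $C^\infty$ boundary $M$. The Cheng–Yau conjecture (see [HHL]) asserts that the Bergman metric of $\Omega$ is Einstein only if $\Omega$ is biholomorphic to the ball. It was known for:

- strongly pseudoconvex domains (Fu–Wong [FW] and Nemirovski–Shafikov [NS] for $n=2$, Huang–Xiao [HX] in general);
- domains of finite type in $\mathbb C^2$ (Savale–Xiao [SX]);
- real-analytic domains, and $h$-extendible domains such as convex domains of finite type (Hsiao–Huang–Li [HHL]);
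- Reinhardt domains (Yuan [Y]).

The Einstein condition was also known to exclude weakly pseudoconvex $h$-extendible boundary points [HHL] and exponentially flat boundary points (Jaiswal [J]). We prove the following.

**Theorem A.** *If $n=2$, the Bergman metric of $\Omega$ is Einstein if and only if $\Omega$ is biholomorphic to the ball.*

**Theorem B.** *Let $n\geq 2$ and suppose that the Bergman metric of $\Omega$ is Einstein. Then every boundary point of finite D'Angelo type is strongly pseudoconvex. In particular, if $\Omega$ is of finite type, it is biholomorphic to the ball.*

By Ebenfelt–Ganguly [EG, Theorem 1.1], the Bergman metric of $\Omega$ is Einstein as soon as it has constant scalar curvature or is extremal. Both theorems therefore hold under those hypotheses too. We do not settle the conjecture for domains of infinite type when $n\ge3$.

**Method.** Dong and Wong [DW] study an incomplete Bergman metric of constant holomorphic curvature by polarizing its potential, as in Calabi's diastasis, and freezing the conjugate variable. This produces the developing map as a Bergman representative coordinate, which then extends across the exceptional set.

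We use this coordinate in §3, and one step of our boundary argument resembles their construction. The strongly pseudoconvex part of $M$ carries a spherical structure, which degenerates at the weakly pseudoconvex points. Polarizing Fefferman's potential, and confining the conjugate variable to a line, extends the developing map formally across every point of finite type (§4). This replaces the Mir–Zaitsev extension theorem used in [HHL], which requires real analyticity. As in [HHL], we then look for the simplest branch points (§5).

Points of infinite type in $\mathbb C^2$ are treated by two approximate conservation laws (§6). The resulting model domains are excluded by a volume inequality for the representative coordinate (§3).

## 2. Quoted results and reduction

For a domain $D$ with Bergman kernel $K_D$, the function
$$\beta_D=\det(\partial_j\bar\partial_k\log K_D)/K_D$$
is a biholomorphic invariant. On the ball it equals $\beta_n=(n+1)^n\pi^n/n!$. Let $U\neq\emptyset$ be the set of strongly pseudoconvex points of $M$. We use the following results.

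**(Q1)** If the Bergman metric of $\Omega$ is Einstein, then $\beta_\Omega\equiv\beta_n$, and $U$ is *spherical*, that is, locally CR diffeomorphic to the sphere ([HHL]; see also [Y, §2]). If moreover $U=M$, then $\Omega$ is biholomorphic to the ball [FW, NS, HX].

**(Q2)** There are a smooth defining function $\rho$, with $\Omega=\{\rho>0\}$, and $\eta\in(0,1)$ such that $-\rho^\eta$ is plurisubharmonic on $\Omega$ [DiF]. We fix these.

**(Q3)** Let $v<0$ be plurisubharmonic on $\Omega$. Let $\alpha$ be a smooth $\bar\partial$-closed $(0,1)$-form, compactly supported in an open set where $v$ is smooth and strictly plurisubharmonic. Then $\bar\partial u=\alpha$ has a solution with
$$\int_\Omega|u|^2\le C\int_\Omega|\alpha|^2_{i\partial\bar\partial(-\log(-v))},$$
where $C$ is absolute (Donnelly–Fefferman; see [B]).

**(Q4)** At a point of finite D'Angelo type, the Levi determinant of $M$ vanishes to finite order [N].

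**(Q5)** Put $J(u)=(-1)^n\det\begin{pmatrix}u&u_j\\u_{\bar k}&u_{j\bar k}\end{pmatrix}$. Near a point of $U$, define
$$u_1=\rho J(\rho)^{-1/(n+1)},\qquad u_s=u_{s-1}\Big(1+\frac{1-J(u_{s-1})}{s(n+2-s)}\Big)\quad(2\le s\le n+1).$$
If $u$ is a local defining function, positive on $\Omega$, smooth up to $M$, and $J(u)=1$, then $u=u_s+O(\rho^{s+1})$ [F].

**Limit models.** Let $\mathcal L$ be the set of continuous functions $r:\mathbb C^n\to\mathbb R$ with the following property. On every ball, $r$ is a uniform limit of functions $\delta^{-1}\rho\circ\Phi$, where $\delta>0$ and $\Phi$ is an injective holomorphic map of that ball into $\mathbb C^n$.

The set $\mathcal L$ is closed under positive multiples, composition with automorphisms of $\mathbb C^n$, and locally uniform limits. Write $Z=(z,w)=(z_1,z',w)$, where $z'$ is absent if $n=2$. For an entire function $f$ of one variable, put
$$r_f=\operatorname{Re}w-|f(z_1)|^2-|z'|^2 .$$

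**Proposition 1.** *If $\beta_\Omega\equiv\beta_n$, then $r_f\notin\mathcal L$ for $f=z_1^m$, $m\ge2$, and for $f=e^{z_1}$.*

**Proposition 2.** *If $U$ is spherical and $M\setminus U$ contains a point of finite D'Angelo type, then $r_{z_1^m}\in\mathcal L$ for some $m\ge2$.*

**Proposition 3.** *If $n=2$, $U$ is spherical and $U\ne M$, then $\mathcal L$ contains $r_{e^{z}}$ or some $r_{z^m}$ with $m\ge2$.*

Theorems A and B follow immediately from these propositions and (Q1).

## 3. Proof of Proposition 1

**Lemma 4.** *Let $D$ be a bounded domain on which $\beta_D$ is a constant $\beta$. Suppose that $K_D(\cdot,p)$ has no zeros and that the representative map*
$$T_j(Z)=\frac{\partial}{\partial\bar\zeta_j}\Big|_{\zeta=p}\log\frac{K_D(Z,\zeta)}{K_D(\zeta,\zeta)}$$
*is injective. Then $\beta\le\beta_n$, with equality only if $T(D)$ is an ellipsoid up to a null set.*

*Proof.* After a linear change of coordinates, the Bergman metric at $p$ is the identity, so $\beta K_D(p,p)=1$. Polarizing the identity $\beta_D=\beta$ gives $\det T'=\beta K_D(\cdot,p)$. By the reproducing property, $K_D(\cdot,p)$ and each $T_jK_D(\cdot,p)$ have squared norm $K_D(p,p)$. Hence
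$$\operatorname{vol}T(D)=\beta,\qquad\int_{T(D)}|\zeta|^2=n\beta .$$
Among sets of volume $\beta$, the second moment is minimized only by the centered ball, up to null sets. If that ball has radius $R$, its second moment is $n\beta R^2/(n+1)$. Thus $R^2\le n+1$, which is the assertion. ∎

For a complete Reinhardt domain and $p=0$, the map $T$ is linear and invertible. In that case the inequality is due to Yuan [Y].

Now suppose that $r_f\in\mathcal L$ for one of the listed $f$, and let $D=\{r_f>0\}$.

**Claim.** $\beta_D\equiv\beta_n$.

The claim gives a contradiction. If $f=z_1^m$, a Cayley transform maps $D$ onto $\{|z_1|^{2m}+|z'|^2+|w|^2<1\}$, contrary to Lemma 4.

If $f=e^{z_1}$, the substitution $\xi=(2z_1-\log w)/j$ maps $D$ onto
$$\{\operatorname{Re}w-|z'|^2>|w|e^{j\operatorname{Re}\xi}\}.$$
As $j\to\infty$, these domains increase to $\{\operatorname{Re}\xi<0,\ \operatorname{Re}w>|z'|^2\}\cong\mathbb B^1\times\mathbb B^{n-1}$. Bergman kernels converge under increasing exhaustion. So the invariant of this product is $\beta_n$, again contrary to Lemma 4.

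*Proof of the claim.* Choose $\Phi_j,\delta_j$ with $\delta_j^{-1}\rho\circ\Phi_j\to r_f$ locally uniformly. Let $K_j$ be the pullback of $K_\Omega$ by $\Phi_j$, including the Jacobian factors.

Every compact subset of $D$ is eventually embedded in $\Omega$ by $\Phi_j$. Hence the $K_j$ are locally bounded, and $\limsup K_j\le K_D$ on the diagonal. By normal families, it suffices to prove
$$\liminf K_j(x,x)\ge |h(x)|^2/\|h\|^2\qquad(x\in D)\tag{3.1}$$
for a dense set of $h\in A^2(D)$.

We may assume that $\int_D(1+|z_1|)|h|^2<\infty$. Indeed, multiply $h$ by $(1+\epsilon w)^{-1}$. In the exponential case, multiply also by $(1+\epsilon/w)^{-1}(1+\epsilon(\log w-2z_1))^{-1}$. These factors have modulus at most one on $D$, tend to $1$ as $\epsilon\to0$, and give the required decay.

*The weight.* Put
$$r_0=\operatorname{Re}w-|z|^2,\quad S=\{r_0>0\},\quad v_0=-r_0^\eta,\quad F=(f(z_1),z',w).$$
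The Hermitian metric
$$\omega=\frac{i\partial\bar\partial v_0}{-v_0}\ge\eta(1-\eta)\,i\partial\bar\partial(-\log r_0)$$
is complete on $S$. Given $\varepsilon>0$, choose $\chi\in C_c^\infty(S,[0,1])$ equal to $1$ on a fixed neighborhood of $F(x)$, with $|\bar\partial\chi|_\omega\le\varepsilon$.

Choose an open set $V\Subset S$ and $\chi_1\in C_c^\infty(V,[0,1])$ equal to $1$ near $\operatorname{supp}\chi$. For small $a>0$, the function $v_1=v_0-a(1-\chi_1)$ is strictly plurisubharmonic near $\overline V$.

Let $\vartheta$ be a smooth function on $\mathbb C$ that equals $1/|z_1|$ for $|z_1|\ge1$, is at least $1$ on the unit disc, and is strictly subharmonic near $0$. Since $f'\ne0$ away from $0$, for small $b>0$ there is $c>0$ such that on $F^{-1}(\overline V)$
$$i\partial\bar\partial(v_1\circ F+b\vartheta(z_1))\ge\tfrac12F^*i\partial\bar\partial v_1+c(1+|z_1|)^{-3}\,i\,dz_1\wedge d\bar z_1.\tag{3.2}$$
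We also require $b\max\vartheta<\min(a,\min_{\overline V}|v_0|)$. For large $R$, put
$$v=v_1\circ F+b\Big(\vartheta(z_1)-\frac1{3R}\Big),\qquad W=F^{-1}(V)\cap\{|z_1|<4R\}\Subset D .$$
Then $v<0$ on $\overline W$ and $v<v_0\circ F$ on $\partial W$. On $E=F^{-1}(\operatorname{supp}\chi)\cap\{|z_1|\le2R\}$ we have $v>v_0\circ F$.

On $\Phi_j(W)$, replace $-(\rho/\delta_j)^\eta$ by its maximum with $v\circ\Phi_j^{-1}$. For large $j$, the result is a negative plurisubharmonic function on $\Omega$ that equals $v\circ\Phi_j^{-1}$ near $\Phi_j(E)$.

*The cutoff.* Let $\kappa=(\chi\circ F)\chi_R(z_1)$, where $\chi_R$ is a standard cutoff between radii $R$ and $2R$. On $E$,
$$i\partial\bar\partial(-\log(-v))\ge \frac{i\partial\bar\partial v}{-v_0\circ F}.$$
By (3.2), the squared norm of $\bar\partial\kappa$ in this metric is at most $4\varepsilon^2+C_\varepsilon R\,\mathbf 1_{\{|z_1|\ge R\}}$, with $C_\varepsilon$ independent of $R$. Moreover, $R\int_{|z_1|\ge R}|h|^2\to0$.

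Fix $R$ large, and transfer $\kappa h$ to $\Omega$ by $\Phi_j$, with the Jacobian factor. By (Q3), a correction of norm at most $C\varepsilon\|h\|$ makes it holomorphic, where $C$ is absolute. The pulled-back correction is holomorphic on a fixed neighborhood of $x$, so its value at $x$ is $O(\varepsilon)$. Letting $j\to\infty$ and then $\varepsilon\to0$ proves (3.1). ∎

## 4. Formal extension of the developing map

**Proposition 5.** *Suppose that $U$ is spherical and that $q\in M$ has finite D'Angelo type. In suitable formal holomorphic coordinates centered at $q$, the Taylor series of $\rho$ is*
$$\sigma\cdot(\operatorname{Re}w-|f(z,w)|^2),$$
*where $\sigma(0)=1$, $f\in\mathbb C[[z,w]]^{n-1}$ and $f(0)=0$.*

*Proof.* Take $q=0$ and $\rho_w(0)\neq0$.

**Step 1: the formal ring.** Put $\mathcal O=\mathbb C[[Z]]$. Taylor series of smooth functions on $M$ lie in the factorial ring
$$\mathcal R=\mathbb C[[Z,\bar Z]]/(\rho)\cong\mathbb C[[z,w,\bar z]].$$
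Let $L_j=\partial_{z_j}-(\rho_{z_j}/\rho_w)\partial_w$. In this presentation, $\bar L_j=\partial/\partial\bar z_j$.

Primes of $\mathcal O$ remain prime in $\mathcal R$. Call their associates *holomorphic* primes, and the conjugates of those *antiholomorphic* primes. We need two facts.

(a) *If $g\in\mathcal R$ divides every $\bar L_jg$, then $g$ is a unit times an element of $\mathcal O$.*

Indeed, let $\mathsf E=\sum\bar z_j\bar L_j$. Then $\mathsf Eg=cg$ with $c\in(\bar z)$. Solve $\mathsf Eh=c$ termwise. Then $\mathsf E(e^{-h}g)=0$, so $e^{-h}g\in\mathcal O$.

Applying (a) to a coprime numerator and denominator shows that an element of $\operatorname{Frac}\mathcal R$ killed by all $\bar L_j$ lies in $\operatorname{Frac}\mathcal O$.

(b) *No prime is both holomorphic and antiholomorphic.*

Suppose that $g,h$ are primes of $\mathcal O$ and that $g$ is associated to $\bar h$ in $\mathcal R$. Setting $\bar Z=0$ shows that $s(Z)=\rho(Z,0)$ divides $g$. By conjugation it also divides $h$. Hence $s-u\bar s=c\rho$ in $\mathbb C[[Z,\bar Z]]$ for some $u,c$. Comparing linear terms gives $c(0)\ne0$. Thus $\rho\in(s,\bar s)$, which contradicts finite type.

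**Step 2: the polarized potential.** Near a point of $U$, a spherical chart extends to a holomorphic map $G$ on the side of $\Omega$, smooth up to $M$, with values in the unit ball. Put $\gamma=1/(n+1)$ and
$$Y=(\det G')^{-\gamma}\binom1G,\qquad\mathbf Y=(Y,\partial_1Y,\dots,\partial_nY),\qquad H_0=\operatorname{diag}(1,-1,\dots,-1).$$
Index rows and columns by $0,\dots,n$, with standard basis $e_0,\dots,e_n$.

The matrix $B=\mathbf Y^*H_0\mathbf Y$ is the bordered Hessian of $u=Y^*H_0Y$. Since $\det\mathbf Y=1$, we have $J(u)=1$. The matrices
$$A_j=\mathbf Y^{-1}\partial_j\mathbf Y=B^{-1}\partial_jB$$
are holomorphic and satisfy $A_je_0=e_j$. With $A=\sum A_j\,dZ_j$, we have $dB=A^*B+BA$.

Let $\lambda=J(\rho)|_M$, so that $U=\{\lambda\ne0\}$. By (Q5) with $s=3$, the restrictions to $U$ of $B_1=\lambda^\gamma B$ and of the $A_j$ do not depend on $G$. Their entries have the form $g/\lambda^N$, with $g$ smooth on $M$.

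By (Q4), $\lambda\ne0$ in $\mathcal R$. Identities between such quotients on $U$ therefore pass to $\mathcal R[1/\lambda]$, because $g|_U=0$ implies $\lambda g=0$ on $M$. From now on we work with Taylor series. We have $\det B_1\neq0$ and
$$dB_1-\gamma\frac{d\lambda}{\lambda}B_1=A^*B_1+B_1A,\qquad B_1e_0=(0,\rho_{\bar1},\dots,\rho_{\bar n})^{\mathsf T}.\tag{4.1}$$
By (a), the entries of the $A_j$ lie in $\operatorname{Frac}\mathcal O$.

**Step 3: factorization of $\lambda$.** Suppose that a prime $\pi$ divides $\lambda$ to order $e>0$ and is neither holomorphic nor antiholomorphic. By the conjugate of (a), $\pi\nmid L_j\pi$ for some $j$. Also, $A$ has no pole along $\pi$.

Let $m$ be the least $\pi$-order of an entry of $B_1$. Since $\rho_{\bar w}$ is a unit, $m\le0$. Evaluate (4.1) on $L_j$, noting that $A^*(L_j)=0$. The left side has an entry of order $m-1$, because $m-\gamma e\ne0$. All entries on the right have order at least $m$. This is a contradiction.

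By (b) and the reality of $\lambda$, we conclude that $\lambda=C\nu p\bar p$. Here $C$ is a constant, $p\in\mathcal O$, and $\nu$ is a real unit with $\nu(0)=1$. Put
$$B_2=\nu^{-\gamma}B_1,\qquad\tilde A=A+\gamma\frac{dp}{p}I .$$
Then $B_2$ is Hermitian with entries in $\mathcal R[1/(p\bar p)]$, the coefficients of $\tilde A$ lie in $\mathcal O[1/p]$, and
$$dB_2=\tilde A^*B_2+B_2\tilde A.\tag{4.2}$$

**Step 4: solving $d\mathbf V=\mathbf V\tilde A$.** Choose $v\in\mathbb C^n$ with $\partial\rho(0)v\neq0$ and $p(\tau v)\neq0$ in $\mathbb C[[\tau]]$. Let $t\in\mathcal O$ solve $\rho(Z,t\bar v)=0$, with $t(0)=0$. Then $(z,t)$ are formal coordinates.

Substitute $\bar Z=t\bar v$ in (4.2). The matrix $B_2$ becomes some $S\in GL_{n+1}(\operatorname{Frac}\mathcal O)$. The form $\tilde A^*$ becomes $b(t)\,dt$, where $b$ has entries in $\mathbb C((t))$. Thus
$$dS=b(t)S\,dt+S\tilde A .\tag{4.3}$$
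Consequently $N=B_2S^{-1}$ satisfies $dN=\tilde A^*N-Nb\,dt$.

Regard $\mathcal R=\mathbb C[[z,t,\bar z]]$ as a subring of $\mathbf k[[t]]$, where $\mathbf k=\operatorname{Frac}\mathbb C[[z,\bar z]]$. By (b), $t\nmid\bar p$. So the $dt$-coefficient $Q$ of $\tilde A^*$ has entries in $\mathbf k[[t]]$.

Solve $\partial_tP=-PQ$ over $\mathbf k[[t]]$, with $P|_{t=0}=I$. The rows of the invertible matrix $PN$ then solve
$$y'=-yb\tag{4.4}$$
over $\mathbf k((t))$.

We descend to $\mathbb C((t))$. Let $y_1,\dots,y_l$, $l\le n+1$, be a $\mathbb C$-basis of the solutions of (4.4) over $\mathbb C((t))$. Choose $l$ Laurent coefficients that give coordinates on this space.

Given a solution over $\mathbf k((t))$, subtract a $\mathbf k$-combination of the $y_i$ to make these coefficients vanish. Any $\mathbb C$-linear functional $\mathbf k\to\mathbb C$, applied coefficientwise, sends the remainder to a solution over $\mathbb C((t))$ with these coefficients zero, hence to zero. So the remainder is zero.

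The $y_i$ therefore span the rows of $PN$, and so form an invertible matrix $E$ over $\mathbb C((t))$. By (4.3), the matrix $\mathbf V=ES\in GL_{n+1}(\operatorname{Frac}\mathcal O)$ satisfies $d\mathbf V=\mathbf V\tilde A$.

**Step 5: removal of the poles.** By (4.2), $H=(\mathbf V^*)^{-1}B_2\mathbf V^{-1}$ is a constant invertible Hermitian matrix. The vector $V=\mathbf Ve_0$ satisfies
$$V=H^{-1}(\mathbf V^*)^{-1}B_2e_0 .$$
Since $B_2e_0\in\mathcal R^{n+1}$, the right side has poles only along antiholomorphic primes. The left side has poles only along holomorphic primes. Hence $V\in\mathcal O^{n+1}$.

We have $\partial_wV=\mathbf Ve_n+\gamma(p_w/p)V$. Thus, in $\mathcal R$,
$$V^*HV=0,\qquad V^*H\partial_wV=\nu^{-\gamma}\rho_w .$$
It follows that $V^*HV=\sigma_1\rho$ in $\mathbb C[[Z,\bar Z]]$ with $\sigma_1(0)=1$, and that $V(0)$ is a nonzero null vector.

Choose a basis in which $V(0)=e_0$ and the Hermitian form is $\operatorname{Re}(\bar y_0y_n)-\sum_{j=1}^{n-1}\epsilon_j|y_j|^2$, with $\epsilon_j=\pm1$. Put $g=V_n/V_0$ and $f_j=V_j/V_0$. Then
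$$\rho=\sigma\Big(\operatorname{Re}g-\sum\epsilon_j|f_j|^2\Big),\qquad\sigma(0)=1.$$
In particular $g_w(0)\ne0$, so $g$ can replace $w$ as a coordinate.

It remains to determine the signs. Take a smooth curve in $M$ through $q$, with parameter $\tau$, on which $\lambda$ has finite order. Along it the Levi matrix is bounded below by a power of $|\tau|$. Up to a positive factor and an error $O(\tau^\infty)$, it equals $X\operatorname{diag}(\epsilon_j)X^*$, where $X$ is a smooth square matrix with Taylor series $(L_kf_j)$. So all $\epsilon_j=1$. ∎

## 5. Proof of Proposition 2

Apply Proposition 5 at a weakly pseudoconvex point of finite type. Then $d=\dim\mathcal O/(f,w)$ is finite. Otherwise $\{f=w=0\}$ would contain a formal curve, whose truncations would contradict finite type.

Fix $N>14d^2$, and truncate the coordinate change and $f$ at order $N$. In the resulting holomorphic coordinates,
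$$\rho=\sigma(\operatorname{Re}w-|f|^2)+O(|Z|^N),\qquad\sigma(0)=1,\tag{5.1}$$
with $\sigma$ smooth. The holomorphic germ $F=(f,w)$ is finite of degree $d$, so $|Z|^d\le C|F(Z)|$. Weak pseudoconvexity gives $\det F'(0)=0$.

**Step 1: critical points with polynomial bounds.** We claim that along a sequence $t\downarrow0$ there are points $x_t$ such that:

- $\operatorname{Re}w=|f|^2$ at $x_t$, and $|F(x_t)|\le Ct$;
- $dF(x_t)$ has rank $n-1$, and its nonzero singular values are at least $ct$.

Let $X$ be the critical hypersurface of $F$. Choose linear target coordinates $(y',y_n)$ with $|y_n|\le C|y'|$ on the hypersurface germ $F(X)$. The map $y'\circ F:X\to(\mathbb C^{n-1},0)$ is finite. It is therefore an unbranched covering outside a proper analytic germ $\Sigma$.

Choose a connected open $\mathbb C^*$-invariant cone $\Gamma\subset\mathbb C^{n-1}\setminus\{0\}$ that misses $\Sigma$ near $0$. On the part of its universal cover lying near $0$, the covering has a holomorphic section $s$.

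The maps $G_t(y')=t^{-1}F(s(ty'))$ are locally bounded. Along a subsequence they converge to a graph $G$ contained in the tangent cone of $F(X)$. That cone has finite fibers over $y'$, so continuity gives $G(e^{i\theta}y')=e^{i\theta}G(y')$.

At $s(ty')$, the differential $dF$ has rank $n-1$, and its image is that of $dG_t(y')$. This image contains $F_w=(f_w,1)$. In the limit, the image of $dG$ contains $(f_w(0),1)$, so $w\circ G\not\equiv0$.

By homogeneity, $\operatorname{Re}(w\circ G)$ takes both signs on some compact arc. On that arc,
$$t^{-1}(\operatorname{Re}w-|f|^2)(s(ty'))\longrightarrow\operatorname{Re}(w\circ G)(y')$$
uniformly. So the left side vanishes at some point $y'_t$ of the arc. Put $x_t=s(ty'_t)$. Cauchy's estimate gives $\|ds(ty'_t)\|\le C/t$. Since $y'\circ F\circ s$ is the identity, the bound on the singular values follows.

**Step 2: coordinates at $x_t$.** All constants below are independent of $t$. Put
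$$\tilde f=f-f(x_t),\qquad\tilde w=w-w(x_t)-2\tilde f\cdot\overline{f(x_t)} .$$
Then $\operatorname{Re}w-|f|^2=\operatorname{Re}\tilde w-|\tilde f|^2$. Use $(z-z(x_t),\tilde w)$ as source coordinates. After unitary changes in $z$ and in $\tilde f$,
$$\tilde f_z(0)=\operatorname{diag}(0,s_2,\dots,s_{n-1}),\qquad s_j\ge ct .$$

The map $\Psi=(z_1,\tilde f_2,\dots,\tilde f_{n-1},\tilde w)$ has bounded second derivatives, and $\|d\Psi(0)^{-1}\|\le C/t$. It therefore has an inverse on the ball of radius $2t^3$, with values within $O(t)$ of $x_t$. In the coordinates $\Psi$, the function $\operatorname{Re}\tilde w-|\tilde f|^2$ becomes
$$\operatorname{Re}w-|z'|^2-|h(z_1,z',w)|^2,\qquad |h|\le1,\quad h(0)=0,\quad h_z(0)=0 .$$

Let $P(z_1)=h(z_1,0,0)$ and $\mu(r)=\max_{|z_1|=r}|P|$. We claim that
$$\mu(r)\ge cr^d\qquad(0<r\le t^3).\tag{5.2}$$
Write the coordinate $z_1$ as $\ell(Z)-\ell(x_t)$, where $\ell$ is a linear form of norm one. The polynomial
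$$Q(\xi,y)=\prod_{F(Z)=y}(\xi-\ell(Z)),$$
with roots counted with multiplicity, is monic of degree $d$. Its coefficients are holomorphic and uniformly bounded for $y$ in a fixed neighborhood of $0$.

At $Z=\Psi^{-1}(z_1,0,0)$ we have $Q(\ell(Z),F(Z))=0$ and $|F(Z)-F(x_t)|\le C|P(z_1)|$. Hence
$$|Q(\ell(x_t)+z_1,F(x_t))|\le C|P(z_1)| .$$
A monic polynomial of degree $d$ has maximum modulus at least $r^d$ on $|z_1|=r$. This proves (5.2).

**Step 3: rescaling.** The function $\log\mu$ is convex in $\log r$. Also $\mu(t^3)\le1$ and $\mu(t^6)\ge ct^{6d}$. So for small $t$, its slope is at most $2d+1$ on $r\le t^6$.

Put $\mu_t=\mu(t^7)$. Then $\mu(Rt^7)\le R^{2d+1}\mu_t$ for $1\le R\le1/t$. Along a subsequence, $P(t^7z_1)/\mu_t$ therefore converges to a nonzero polynomial $P_\infty$ with $P_\infty(0)=P_\infty'(0)=0$.

By (5.2) and the Schwarz lemma, $ct^{7d}\le\mu_t\le t^8$. Cauchy's estimates and $h_z(0)=0$ give, on compact sets,
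$$h(t^7z_1,\mu_tz',\mu_t^2w)=P(t^7z_1)+O(t\mu_t).$$
Let $\Phi_t=\Psi^{-1}(t^7z_1,\mu_tz',\mu_t^2w)$. On compact sets, its values satisfy $|Z|=O(t^{1/d})$ in the coordinates of (5.1). The remainder in (5.1), divided by $\mu_t^2$, is thus $O(t^{N/d-14d})=o(1)$.

Hence $\mu_t^{-2}\rho\circ\Phi_t\to r_{P_\infty}$, and $r_{P_\infty}\in\mathcal L$. Weighted dilations at the origin now give $r_{z_1^m}\in\mathcal L$, where $m=\operatorname{ord}_0P_\infty\ge2$. ∎

## 6. Proof of Proposition 3

Let $n=2$, and assume that $\mathcal L$ contains no $r_{z^m}$ with $m\ge2$. We show that $r_{e^z}\in\mathcal L$.

Let $q$ be a point of the compact set $M\setminus U$ farthest from the origin. We work in a small neighborhood of $q$ in $M$, where we may assume $\rho_w\ne0$.

### 6.1. The sphericity equation

Put
$$p=-\frac{\rho_z}{\rho_w},\qquad L=\partial_z+p\,\partial_w,\qquad T=\frac{\partial_w}{\rho_w}-\frac{\partial_{\bar w}}{\rho_{\bar w}},\qquad\lambda=\rho_w\bar Lp .$$
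In this section $\lambda\ge0$ is the Levi form evaluated on $L$. We have
$$[\bar L,L]=\lambda T,\qquad[L,T]=\alpha T,\qquad[\bar L,T]=\bar\alpha T$$
for a smooth function $\alpha$. The Jacobi identity gives $L\bar\alpha-\bar L\alpha=T\lambda$. On $U$, define
$$a=L\log\lambda+\alpha,\qquad k=\bar La,\qquad b=(\bar L-\bar a)k,\qquad c=(L-a)b .$$
The preceding identities show that $k$ is real.

Let $G$ be a local CR diffeomorphism into the unit sphere. Differentiating $\bar G\cdot G=1$ gives $\bar G\cdot LG=\bar G\cdot L^2G=0$, so $\det(LG,L^2G)=0$. That is,
$$Lp=-\frac{\det(G_z+pG_w,\ G_{zz}+2pG_{zw}+p^2G_{ww})}{\det G'} .$$
This is the classical fact that $Lp$ is a cubic polynomial in $p$ with CR coefficients. The operator $\mathcal D=(\rho_w/\lambda)\bar L$ kills CR functions, and $\mathcal Dp=1$. Hence $\mathcal D^4Lp=0$.

Applying the commutators with $T$ to the function $w$ gives
$$\rho_wTp=-L\log\rho_w-\alpha,\qquad\bar L\log\rho_w=-\bar\alpha.$$
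Therefore
$$\mathcal DLp=a-2(L\log\rho_w+\alpha),\qquad\bar L\mathcal DLp=k+\psi,$$
where $\psi=2T\lambda-2\lambda T\log\rho_w$ is smooth across $M\setminus U$. Since $\bar L\log(\lambda/\rho_w)=\bar a$, we obtain
$$(\bar L-2\bar a)(\bar L-\bar a)(k+\psi)=0\quad\text{on }U.\tag{6.1}$$

### 6.2. Rescaling along horizontal discs

For $x\in M$ and small $\zeta\in\mathbb C$, let $e_x(\zeta)=\exp(\zeta L+\bar\zeta\bar L)(x)$.

**Lemma 6.** *Let $x_j$ be points of our neighborhood, let $r_j\downarrow0$, and let $m_j>0$ be bounded. Put $E_j(\zeta)=e_{x_j}(r_j\zeta)$ and $\delta_j=m_jr_j^2$. Suppose that the functions $\Lambda_j=\lambda\circ E_j/m_j$ are locally uniformly bounded on $\mathbb C$.*

*(i) For $g$ smooth on an open subset of $M$,*
$$\partial_\zeta(g\circ E_j)=r_j(Lg)\circ E_j+O(\delta_j)\,(Tg)\circ E_j$$
*locally uniformly. The same holds for $\partial_{\bar\zeta}$ and $\bar L$.*

*(ii) If $\Lambda_j\to\varphi_{\zeta\bar\zeta}$ locally uniformly, with $\varphi$ smooth and real, then $\operatorname{Re}w-\varphi(z)\in\mathcal L$.*

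*Proof.* The form $\theta=\rho_w(dw-p\,dz)$ is purely imaginary on $M$. The coframe $dz,d\bar z,\theta$ is dual to $L,\bar L,T$, so
$$d\theta=\lambda\,dz\wedge d\bar z-(\alpha\,dz+\bar\alpha\,d\bar z)\wedge\theta .$$
The form $\theta_j=\delta_j^{-1}E_j^*\theta$ vanishes on radial vectors. Writing $\zeta=se^{i\vartheta}$ and $\theta_j=ig_j\,d\vartheta$, we get
$$\partial_sg_j=-2s\Lambda_j+O(r_j)g_j,\qquad g_j|_{s=0}=0.\tag{6.2}$$
Thus $g_j=O(s^2)$ and the $\theta_j$ are locally bounded. This proves (i).

In case (ii), equation (6.2) shows that $\theta_j$ converges locally uniformly to an imaginary form $\theta_\infty$. It satisfies $d\theta_\infty=\varphi_{\zeta\bar\zeta}\,d\zeta\wedge d\bar\zeta$ weakly.

Pass to a subsequence with $\rho_w(x_j)\to\tau\neq0$, and let $W_j=w\circ E_j$. Then $\tau\bar\partial W_j/\delta_j\to\theta_\infty^{0,1}$. On any fixed disc, the Cauchy transform gives uniformly convergent solutions $u_j\to u$ of $\bar\partial u_j=\tau\bar\partial W_j/\delta_j$.

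Since $\theta_\infty=\bar\partial u-\partial\bar u$, the function $2\operatorname{Re}u-\varphi$ is harmonic. Adding one holomorphic function to all the $u_j$, we may assume that it vanishes. The maps
$$\Phi_j(\zeta,w)=\Big(z(x_j)+r_j\zeta,\ W_j(\zeta)+\frac{\delta_j}{\tau}\big(\tfrac w2-u_j(\zeta)\big)\Big)$$
are holomorphic and injective. Taylor expansion of $\rho$ at $E_j(\zeta)$ gives $\delta_j^{-1}\rho\circ\Phi_j\to\operatorname{Re}w-\varphi(\zeta)$. ∎

### 6.3. The Levi form varies slowly

A *word* $X$ is a composition of $|X|\geq 0$ operators, each equal to $L$ or $\bar L$.

**Lemma 7.** *Near $q$, for every word $X$ and every $\varepsilon>0$,*
$$|X\lambda|\le C_{X,\varepsilon}\lambda^{1-\varepsilon},\qquad|XT\lambda|\le C_{X,\varepsilon}\lambda^{1/2-\varepsilon}\qquad\text{on }U.$$

*Proof.* We first show that, for each $\varepsilon>0$ and all $x$ with $\lambda(x)>0$ sufficiently small,
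$$|\lambda(e_x(\zeta))-\lambda(x)|\le\tfrac12\lambda(x)\qquad\text{for }|\zeta|\le\lambda(x)^\varepsilon.\tag{6.3}$$
Otherwise take counterexamples $x_j$ with $\lambda(x_j)\to0$. Put
$$r_j=\lambda(x_j)^\varepsilon,\qquad m_j=\max_{|\zeta|\le1}\lambda\circ E_j\ge r_j^{1/\varepsilon}.$$
For every smooth $g$, the derivatives of $m_j^{-1}g\circ E_j$ of order greater than $1/\varepsilon$ tend to zero. So a subsequence of $\Lambda_j$ converges smoothly on compact sets to a polynomial $\Lambda\ge0$. The failure of (6.3) makes its oscillation on the unit disc at least $1/3$.

By Lemma 6(i) and induction on $|X|$, the functions $r_j^{|X|}m_j^{-1}(X\lambda)\circ E_j$ converge to the corresponding derivatives of $\Lambda$. At each stage, locally uniform convergence implies smooth convergence, because all high derivatives tend to zero.

Multiply (6.1) by $r_j^4$ and pass to the limit. The terms involving $\alpha$ and $\psi$ disappear, and on $\{\Lambda>0\}$ we get
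$$\partial_{\bar\zeta}\big(\Lambda^{-1}\partial_{\bar\zeta}\kappa\big)=0,\qquad\kappa=\Lambda^{-1}(\log\Lambda)_{\zeta\bar\zeta}.$$
By dilation, the top homogeneous part $\Lambda_0$ of $\Lambda$ satisfies the same equation, with its own function $\kappa_0$. Let $e\geq 1$ be its degree.

The rational function $\Lambda_0^{-1}\partial_{\bar\zeta}\kappa_0$ is holomorphic and homogeneous, so it is a multiple of $\zeta^{-2e-3}$. Integrating in $\bar\zeta$ and using homogeneity gives $\kappa_0\in\mathbb C[\zeta,\zeta^{-1},\bar\zeta]$. Being real, $\kappa_0$ is a polynomial. Having negative degree, it is zero.

Thus $\partial_\zeta\log\Lambda_0$ is a multiple of $1/\zeta$, and $\Lambda_0=C|\zeta|^{2m-2}$ with $C>0$ and $m\ge2$. Lemma 6(ii), followed by dilation, gives $r_{z^m}\in\mathcal L$. This contradiction proves (6.3).

Now let $X_1,\dots,X_l\in\{L+\bar L,\ i(L-\bar L)\}$ and
$$y(t)=\exp(t_lX_l)\circ\dots\circ\exp(t_1X_1)(x).$$
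If $\lambda(x)$ is small, iterating (6.3) gives $\lambda(y(t))\le2^l\lambda(x)$ on the cube $|t_i|\le\lambda(x)^{2\varepsilon}$. Since $\lambda$ is smooth and nonnegative, $|T\lambda|\le C\sqrt\lambda$. So $T\lambda(y(t))=O(\lambda(x)^{1/2})$ on the same cube.

Both functions of $t$ have uniformly bounded derivatives of each order. By Taylor's theorem with a remainder of high order, their derivatives $\partial_{t_1}\cdots\partial_{t_l}$ at $0$ are $O(\lambda(x)^{1-2l\varepsilon})$ and $O(\lambda(x)^{1/2-2l\varepsilon})$ respectively. These derivatives are $X_1\cdots X_l\lambda(x)$ and $X_1\cdots X_lT\lambda(x)$. Since $\varepsilon$ is arbitrary, the lemma follows. ∎

### 6.4. Two approximate conservation laws

Let $\mathcal A$ be the algebra of functions on $U$ near $q$ generated by the smooth functions on $M$ and all $X\lambda/\lambda$. Let $\mathcal N\subset\mathcal A$ be the ideal generated by $\lambda$ and all $XT\lambda$. Both are stable under $L$, $\bar L$ and conjugation.

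By Lemma 7, elements of $\mathcal A$ are $O(\lambda^{-\varepsilon})$ for every $\varepsilon>0$, and elements of $\mathcal N$ are $O(\lambda^{1/3})$.

Commuting $T$ through a word shows that $TX\lambda\in\mathcal N$. Hence $\lambda T\mathcal A\subset\mathcal N$, so $L$ and $\bar L$ commute modulo $\mathcal N$. Also $\psi\in\mathcal N$. Equation (6.1) and the identities $\bar La=L\bar a=k$ now give, modulo $\mathcal N$,
$$\bar Lb\equiv2\bar ab,\qquad c\equiv\bar c,\qquad\bar Lc\equiv kb+2\bar ac .\tag{6.4}$$
Define
$$I_2=c-\tfrac12k^2,\qquad I_3=|b|^2-kI_2-\tfrac16k^3 .$$
These are modeled on the first integrals of Calabi's extremal metrics on a Riemann surface. Both are real modulo $\mathcal N$.

From (6.4) and $\bar Lk=b+\bar ak$ we get $\bar LI_2\equiv2\bar aI_2$, and then
$$LI_3\equiv\bar b\,(c-I_2-\tfrac12k^2)+3aI_3=3aI_3 .$$
Thus $LI_\nu\equiv\nu aI_\nu$ and $\bar LI_\nu\equiv\nu\bar aI_\nu$ for $\nu=2,3$.

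Call a Lipschitz path *horizontal* if its velocity is $\dot zL+\dot{\bar z}\bar L$ almost everywhere. Measure its length by $|dz|$. Along a horizontal path in $U$, parametrized by length,
$$\Big|\frac{d}{ds}\big(\lambda^{-\nu}I_\nu\big)\Big|\le C|\lambda^{-\nu}I_\nu|+C\lambda^{1/3-\nu}.$$
Suppose that such a path, of length at most one, joins a fixed point $x_*$ to $x$. Let $\lambda_{\min}$ be the minimum of $\lambda$ on it. Gronwall's inequality gives
$$|I_\nu(x)|\le C(x_*)\,\lambda(x)^\nu\lambda_{\min}^{1/3-\nu}.\tag{6.5}$$

### 6.5. Choice of centers

Suppose that $\lambda\circ e_q$ vanished near $0$. The equation (6.2) would give $e_q^*\theta=0$. Then $e_q$ would be a nonconstant holomorphic disc in $M\setminus U$, contradicting the choice of $q$.

So there is $x_*=e_q(\zeta)\in U$ with $\zeta$ arbitrarily small. We take $\zeta$ so small that all paths below stay in our neighborhood and have length at most one.

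By Arzelà–Ascoli there is a shortest horizontal path $\gamma:[0,s_0]\to M$ from $M\setminus U$ to $x_*$, parametrized by length. The horizontal distance from $\gamma(s)$ to $M\setminus U$ is $s$. By Lemma 7, every positive power of $\lambda$ is Lipschitz along $\gamma$. Hence $\lambda(\gamma(s))$ vanishes to infinite order at $s=0$.

For each integer $l\geq 2$, the function $\log\lambda(\gamma(s))-l\log s$ therefore tends to $-\infty$ as $s\downarrow0$. Let $s_l<s_0/l$ be the largest point where it equals its minimum on $[s_0/l,s_0]$ minus one. With $y_l=\gamma(s_l)$,
$$\lambda(\gamma(s))\ge(s/s_l)^l\lambda(y_l)\qquad(s_l\le s\le s_0).\tag{6.6}$$
It follows that $2|L\log\lambda|(y_l)\ge l/s_l$. So the function $\Theta=|a|+|k|^{1/2}$ satisfies $s_l\Theta(y_l)\to\infty$.

Fix $R>0$ and take $l$ large. We use the standard Zalcman-type selection, starting from $y=y_l$. If $\Theta(e_y(\zeta))\ge2\Theta(y)$ for some $|\zeta|\le R/\Theta(y)$, replace $y$ by such a point with $|\zeta|$ minimal. Repeat as long as possible.

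Every point examined is reached from $y_l$ by a horizontal path of length at most $2R/\Theta(y_l)<s_l/2$. These points lie in a compact subset of $U$. The process therefore stops, at a point $x_l$, after at most $\log_2\Theta(x_l)$ steps.

Since $\Theta(x_l)\to\infty$ and $\Theta=O(\lambda^{-\varepsilon})$ for all $\varepsilon$, we have $\lambda(x_l)\to0$, and the number of steps is $o(|\log\lambda(x_l)|)$. Along each step, and along each radius of the final disc, $\log\lambda$ varies by at most $5R$. Hence
$$\lambda=\lambda(x_l)^{1+o(1)}$$
uniformly on all these segments.

Join $x_*$ to $y_l$ along $\gamma$, and continue along these segments. By (6.5) and (6.6),
$$|I_2|+|I_3|\le\lambda(x_l)^{1/3-o(1)}\longrightarrow0$$
uniformly on the final disc.

Now let $R\to\infty$ and take a diagonal sequence. We obtain points $x_j$ and scales $r_j=1/\Theta(x_j)\to0$ such that, on discs exhausting $\mathbb C$,
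$$r_j\,\Theta\circ E_j\le2,\qquad I_2\circ E_j\to0,\qquad I_3\circ E_j\to0 .\tag{6.7}$$

### 6.6. The limit is the exponential model

Take $m_j=\lambda(x_j)$. By (6.7) and the definitions of $I_2,I_3$, the functions
$$\log\Lambda_j,\quad r_j\,a\circ E_j,\quad r_j^2\,k\circ E_j,\quad r_j^3\,b\circ E_j,\quad r_j^4\,c\circ E_j$$
are locally uniformly bounded. For the first, integrate along radii.

Apply Lemma 6(i) to $g=\log\lambda,a,k,b$. In each case $\lambda Tg$ is bounded, so the error term is $O(r_j^2)$. By the definitions and (6.4), the first four functions then have locally bounded $\bar\zeta$-derivatives. The Cauchy–Pompeiu formula makes them locally equicontinuous.

Pass to a locally uniform limit, and keep the names $\Lambda,a,k,b$. Then $\Lambda(0)=1$, and $|a|+|k|^{1/2}$ is at most $2$ and equals $1$ at the origin. On all of $\mathbb C$,
$$(\log\Lambda)_\zeta=a,\qquad a_{\bar\zeta}=k,\qquad k_{\bar\zeta}=b+\bar ak,$$
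$$b_{\bar\zeta}=2\bar ab,\qquad b_\zeta=\tfrac12k^2+ab,\qquad|b|^2=\tfrac16k^3 .$$
The differential equations hold weakly, and ellipticity of $\partial_{\bar\zeta}$ makes all the functions smooth. The function $\kappa=k/\Lambda\ge0$ satisfies
$$|\kappa_\zeta|^2=\tfrac16\Lambda\kappa^3,\qquad\kappa_{\zeta\bar\zeta}=\tfrac12\Lambda\kappa^2 .$$
By the first equation and Gronwall's inequality, $\kappa$ vanishes identically or nowhere. If it vanishes nowhere, then
$$(\kappa^{-2})_{\zeta\bar\zeta}=-2\kappa^{-3}\kappa_{\zeta\bar\zeta}+6\kappa^{-4}|\kappa_\zeta|^2=0 .$$
A positive harmonic function on $\mathbb C$ is constant, and this contradicts the first equation.

So $k\equiv0$. Then $a$ is a bounded entire function, hence a constant, and $|a|=1$. Thus $\Lambda=|e^{a\zeta}|^2$. Lemma 6(ii) with $\varphi=|e^{a\zeta}|^2$, followed by a rotation of $z$, gives $r_{e^z}\in\mathcal L$.

This proves Proposition 3 and completes the proofs of Theorems A and B. ∎
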